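\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\n}{\mathfrak n}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{On the complex curves covered by the Shimura curves $X_0^D(N)$}
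\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_0^D(N)$ be the compact Shimura curve of discriminant $D>1$ and level $N$. We prove that, for each $g\geq 2$, only finitely many complex curves of genus $g$ are covered by one of the curves $X_0^D(N)$. Both $D$ and $N$ vary, and nothing is assumed about the field of definition of the curve or of the covering. This is the analogue, for these Shimura curves and over $\CC$, of a conjecture of Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen. It follows from a lower bound for the degree of an arbitrary quotient of the Jacobian of $X_0^D(N)$ over $\CC$.
\end{abstract}

\maketitle

\section{Curves covered by Shimura curves}\label{S:results}

Let $D$ be a product of an even number of distinct primes, and let $N\geq 1$ be prime to $D$. An Eichler order of level $N$ in the quaternion algebra over $\QQ$ of discriminant $D$ determines a Shimura curve $X_0^D(N)$ over $\QQ$, whose Jacobian we denote by $J_0^D(N)$. Its hyperbolic area is $\frac{\pi}{3}\mu(D,N)$, where
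\[
\mu(D,N):=N\prod_{p\mid D}(p-1)\prod_{p\mid N}(1+1/p),
\]
so its genus is at most $1+\mu(D,N)/12$. For $D=1$ it is the modular curve $X_0(N)$. For $D>1$ it has no cusps.

By the theorem of de Franchis and Severi, a fixed curve covers only finitely many curves of genus at least $2$. Baker, Gonz\'alez-Jim\'enez, Gonz\'alez and Poonen \cite{BGGP} conjectured that the modular curves $X_1(N)$, taken all together, cover only finitely many curves over $\QQ$ of each genus $g\geq 2$. We answer the corresponding question for the compact curves $X_0^D(N)$, with $\QQ$ replaced by $\CC$.

\subsection{Curves}

\begin{thm}\label{T:curves}
Fix $g\geq 2$. Up to isomorphism, there are only finitely many smooth projective curves $X/\CC$ of genus $g$ that admit a non-constant morphism $X_0^D(N)_\CC\to X$ for some $D>1$ and some $N$. Moreover, only finitely many $D$ occur.
\end{thm}

The genus can be replaced by the gonality.

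\begin{cor}\label{C:gonality}
Only finitely many complex curves of genus at least $2$ and of given gonality are covered by a curve $X_0^D(N)$ with $D>1$. For all sufficiently large $D$, no curve $X_0^D(N)$ covers a hyperelliptic curve of genus at least $2$.
\end{cor}

\begin{proof}
Let $\pi\colon X_0^D(N)_\CC\to X$ be non-constant, where $X$ has genus $g\geq 2$ and gonality $\gamma$. The gonality of $X_0^D(N)_\CC$ is at least $\mu(D,N)/128$, cf.~\cite{Abr}, so $\gamma\deg\pi\geq\mu(D,N)/128$. The Riemann--Hurwitz formula gives
\begin{equation}\label{E:RH}
(g-1)\deg\pi\leq\mu(D,N)/12.
\end{equation}
Therefore $g\leq 1+32\gamma/3$, and Theorem~\ref{T:curves} applies.
\end{proof}

\subsection{Abelian varieties}

Let $J$ be a Jacobian, identified with its dual, and let $\xi\colon J\to B$ be a surjective homomorphism of abelian varieties. Then $\xi\xi^\vee\colon B^\vee\to B$ is a polarization. Define
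\[
m(\xi):=\deg(\xi\xi^\vee)^{1/2}.
\]
If $B$ is an elliptic curve, this is the degree of the corresponding map of curves. For any isogeny $\psi\colon B\to B'$, we have $m(\psi\xi)=\deg\psi\cdot m(\xi)$.

Every quotient $B$ of $J_0^D(N)_\CC$ can be defined over $\Qbar$, so it has a stable Faltings height $h(B)$. Recall that $h(B)$ is bounded from below in terms of $\dim B$, and that an isogeny of degree $n$ changes it by at most $\frac12\log n$.

\begin{thm}\label{T:abelian}
Fix $g\geq 1$. Consider the surjective homomorphisms $\xi\colon J_0^D(N)_\CC\to B$ with $D>1$ and $\dim B=g$.
\begin{enumerate}
\item There are constants $c,\kappa>0$, depending only on $g$, such that
\[
m(\xi)^{1/g}\geq c\,\mu(D,N)\,\big(De^{h(B)}\big)^{\kappa}.
\]
\item For each $T>0$, the $\xi$ that satisfy $m(\xi)^{1/g}\leq T\mu(D,N)$ have only finitely many targets $B$ up to isomorphism.
\end{enumerate}
\end{thm}

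\begin{proof}[Proof of Theorem~\ref{T:curves}]
Let $\pi\colon X_0^D(N)_\CC\to X$ be non-constant and let $B$ be the Jacobian of $X$. Since $\pi_*\pi^*$ is multiplication by $\deg\pi$, we have $m(\pi_*)^{1/g}=\deg\pi\leq\mu(D,N)/12$ by (\ref{E:RH}). Theorem~\ref{T:abelian} leaves finitely many possibilities for $D$ and $B$. An abelian variety has finitely many principal polarizations up to isomorphism \cite{NN}, so Torelli's theorem completes the proof.
\end{proof}

\begin{remark}
Theorem~\ref{T:curves} fails for $g=1$, since every elliptic curve over $\QQ$ with two primes of multiplicative reduction is covered by some $X_0^D(N)$ with $D>1$. We do not prove the theorem for other level structures, such as $X_1^D(N)$, or for quaternion algebras over other totally real fields. The proof uses that all the twists between the relevant newforms are quadratic.
\end{remark}

\subsection{Earlier work}

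The conjecture of \cite{BGGP} is proved in that paper for curves whose differentials pull back to the new subspace. The proof recovers the curve from $q$-expansions, which are not available when $D>1$. Finiteness theorems for the Shimura curves themselves can be found in Voight \cite{Voi} and Qiu \cite{Qiu}.

For an elliptic curve over $\QQ$ of conductor $DN$ and a map defined over $\QQ$, an inequality like Theorem~\ref{T:abelian}(i) follows from known results. One combines the lower bound for the classical modular degree, cf.~Watkins \cite{Wat}, with the comparison of degrees due to Ribet and Takahashi \cite{RT}, as developed by Pasten \cite{Pas}. Our proof follows this outline, but it has three further difficulties to overcome. A factor of small dimension over $\CC$ may come from a newform whose coefficient field has arbitrarily large degree. The map $\xi$ may combine arbitrarily many twists and oldforms. Finally, the comparison of degrees is made once for each pair of primes dividing $D$, and no uniform bound on isogenies is known that would control the accumulated loss.

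\subsection{Overview}

In \S\ref{S:factors}, we describe the simple factors of $J_0^D(N)_\CC$ and state Proposition~\ref{P:key}, which treats maps that come from a single newform. In \S\ref{S:components}, we bound isogenies using the toric reduction at the primes dividing $D$; the bound improves as $D$ grows. This allows us, in \S\ref{S:lowering}, to pass from $J_0^D(N)$ to $J_0(DN)$ at negligible cost. In \S\ref{S:cusp}, we work at the cusp $\infty$ of $X_0(DN)$ and prove Proposition~\ref{P:key}. We deal with quadratic twists in \S\ref{S:twists} and prove Theorem~\ref{T:abelian} in \S\ref{S:proof}.

\medskip
\noindent\textit{Notation.} Let $\nu(n)$ be the number of primes dividing $n$. Set $h^+(A)=\max\{1,h(A)\}$, and write $\Hom^0$ and $\End^0$ for $\Hom\otimes\QQ$ and $\End\otimes\QQ$. The letters $C$, $c$ and $\kappa$ denote positive constants that depend only on the dimension $g$ or $d$ under discussion; they may change from line to line. We write $o(H)$ for a quantity whose absolute value is at most $\varepsilon H+C_\varepsilon$ for every $\varepsilon>0$, where $C_\varepsilon$ depends only on $\varepsilon$ and this dimension. For example, $\nu(n)=o(\log n)$.

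\section{Simple factors}\label{S:factors}

\subsection{Newforms}\label{SS:newforms}

All our newforms have weight $2$ and trivial character. Let $f=\sum a_nq^n$ be a newform of level $M$, let $E$ be its totally real coefficient field, and let $A_f/\QQ$ be the associated abelian variety. We have $\End^0(A_f)=E$. Define
\[
M_1=\prod_{p\,\|\,M}p\quad\text{and}\quad M_2=\prod_{p^2\mid M}p.
\]
For $p\mid M_1$, the variety $A_f$ has purely toric reduction, and Frobenius acts on the character group by $a_p=\pm1$. For $p\mid M_2$, we have $a_p=0$ and the identity component of the special fiber of the N\'eron model is unipotent, cf.~\cite{Car}.

If $D>1$, then $J_0^D(N)$ is isogenous over $\QQ$ to the $D$-new part of $J_0(DN)$, cf.~\cite{Rib2}. It is thus isogenous to a product of varieties $A_f$ with $D\mid M_1$. We say that these $f$ \emph{occur} in $J_0^D(N)$.

Assume from now on that $M_1>1$; in particular, $f$ does not have complex multiplication. Let $F\subseteq E$ be the field generated by the $a_\ell^2$ for all but finitely many primes $\ell\nmid M$. We use the following results of Ribet \cite{Rib1}.
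\begin{itemize}
\item The characters $\chi$ for which $f\otimes\chi$ is Galois conjugate to $f$ are the characters of a compositum $k=k_f$ of quadratic fields, and $[k:\QQ]=[E:F]$.
\item All endomorphisms of $(A_f)_{\Qbar}$ are defined over $k$, and they span a central simple $F$-algebra with maximal subfield $E$.
\item If $A_{f'}$ and $A_f$ have a common factor over $\Qbar$, then $f'$ is Galois conjugate to a twist $f\otimes\chi$. Here $\chi^2=1$, since both forms have trivial character.
\end{itemize}
The field $k$ is unramified at the primes $p\nmid M_2$, since a twist ramified at such a prime has level divisible by $p^2$. Therefore
\begin{equation}\label{E:degree k}
[k:\QQ]\leq 2^{\nu(M)+1}.
\end{equation}

The variety $(A_f)_k$ is isogenous to a power of a geometrically simple variety $A$. The algebra $\End^0(A)$ is a division algebra of some dimension $t^2$ over $F$, and $\dim A=t[F:\QQ]$. It acts on the character space of $A$ at a place above $M_1$, which has dimension $\dim A$ over $\QQ$. This forces $t=1$. So $\End^0(A)=F$ and $\dim A=[F:\QQ]=:d$.

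Let $\OO$ be the ring of integers of $F$. Define $\calC_f$ to be the class of abelian varieties over $k$ that are $k$-isogenous to $A$ and have endomorphism ring $\OO$. It is non-empty and is stable under conjugation by $\Gal(k/\QQ)$.

Take any $A\in\calC_f$. The Weil restriction $\Res_{k/\QQ}A$ has the same dimension as the $\QQ$-simple variety $A_f$ and receives a non-zero map from it, so the two are isogenous. Let $J$ be one of our Jacobians and let $J_f$ be its largest optimal quotient that is isogenous to a power of $A_f$. Every $k$-homomorphism $J\to A$ then factors through $J_f$. It is $F$-linear on $J_f$, where $a_\ell^2$ acts as the Hecke operator $T_\ell^2$.

\subsection{Isogeny estimates}

The following estimates are due to Masser and W\"ustholz \cite{MW1,MW2}. For versions that are free of polarizations and explicit in the degree of the field, see Gaudron and R\'emond \cite{GR1,GR2}.

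\begin{thm}\label{T:MW}
Let $A$ be an abelian variety of dimension $g$ over a number field $L$.
\begin{enumerate}
\item If $A'/L$ is isogenous to $A$ over $L$, then there is an isogeny $A\to A'$ of degree at most $C([L:\QQ]h^+(A))^C$.
\item If $\End^0(A)$ is a totally real field, then its discriminant is at most $C([L:\QQ]h^+(A))^C$.
\end{enumerate}
\end{thm}

For $A\in\calC_f$, set $H=h^+(A)+\log M$. By (\ref{E:degree k}), the discriminant $d_F$ of $F$ and the degree of $k$ satisfy
\begin{equation}\label{E:disc}
\log d_F+\log[k:\QQ]=o(H).
\end{equation}

The next three sections are devoted to the following.

\begin{prop}\label{P:key}
Suppose that $D>1$ and that the newform $f$ of level $M$ occurs in $J_0^D(N)$. Take $A\in\calC_f$ of dimension $d$ and a non-zero homomorphism $\xi\colon J_0^D(N)_k\to A$. Then
\[
\log m(\xi)\geq d\log\mu(D,N)+\kappa\,(h^+(A)+\log M)-C.
\]
\end{prop}

\section{Component groups}\label{S:components}

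We first recall some facts from \cite[IX]{SGA7} and \cite[Ch.~III]{FC}. Let $A$ be an abelian variety over a number field, with semistable reduction at a place $w$. Let $X_w(A)$ be the geometric character group of the toric part of the reduction, and set $Y_w(A)=X_w(A^\vee)$. There is a non-degenerate monodromy pairing
\[
u_A\colon X_w(A)\times Y_w(A)\to\ZZ.
\]
For a homomorphism $\psi\colon A\to A'$ of such varieties, we have $u_A(\psi^*x,y)=u_{A'}(x,\psi_*y)$. The adelic Tate module $T(A)$ has $Y_w(A)\otimes\widehat\ZZ$ as a functorial quotient.

Suppose that the reduction is purely toric. The geometric component group $\Phi_w(A)$ is the cokernel of $Y_w(A)\to\Hom(X_w(A),\ZZ)$; denote its order by $c_w(A)$. Analytically, $A$ is the quotient of a torus by $Y_w(A)$. Let $W$ be the image in $A$ of the torsion subgroup of this torus. If $\psi\colon A\to A'$ is an isogeny with kernel $Z$, then the cokernels of $\psi^*$ and $\psi_*$ have orders $|Z\cap W|$ and $[Z:Z\cap W]$, respectively. When $A$ and $A'$ lie in $\calC_f$, all of this is $\OO$-linear. So for each prime $\lambda$ of $\OO$,
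\begin{equation}\label{E:length}
\operatorname{length}_\lambda\Phi_w(A')=\operatorname{length}_\lambda\Phi_w(A)+2\operatorname{length}_\lambda(Z\cap W)-\operatorname{length}_\lambda Z.
\end{equation}

\begin{lemma}\label{L:height}
For $A\in\calC_f$, we have
\[
\frac1{[k:\QQ]}\sum_{w\mid M_1}c_w(A)^{1/d}\log\Nm w\leq Ch^+(A).
\]
In particular, $\log M_1\leq Ch^+(A)$.
\end{lemma}

\begin{proof}
The variety $(A\times A^\vee)^4$ has height $8h(A)$ and, by Zarhin's trick, a principal polarization. De Jong and Shokrieh \cite{dJS} prove that a semistable principally polarized abelian variety over a number field $L$ has height at least
\[
-C+\frac1{[L:\QQ]}\sum_v\varrho_v\log\Nm v.
\]
Here $\varrho_v\geq 0$ is the mean of $\|z\|^2$ over the Voronoi cell of the monodromy lattice at the finite place $v$. Comparing this cell with a ball of equal volume shows that $\varrho_v\geq c\,\Delta^{1/r}$ for a lattice of rank $r\geq1$ and Gram determinant $\Delta$.

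Apply this over an extension $L/k$ where $A$ is semistable. If $v$ lies over $w\mid M_1$ with ramification index $e_v$, then $r=8d$ and $\Delta=e_v^{8d}c_w(A)^8$. This gives the first inequality. The second follows because $k$ is unramified at the primes dividing $M_1$.
\end{proof}

\begin{lemma}\label{L:cyclic}
Let $D>1$ divide $M_1$. If $A\in\calC_f$ has a $k$-rational $\OO$-submodule $Z\cong\OO/\n$, then
\[
\Nm\n\leq C\big(1+h^+(A)/\log D\big)^{2d}.
\]
\end{lemma}

\begin{proof}
Write $\n=\prod\lambda^{s_\lambda}$. Let $A'$ and $A''$ be the quotients of $A$ by the submodules of $Z$ with annihilators $\prod\lambda^{\lfloor s_\lambda/2\rfloor}$ and $\prod\lambda^{\lceil s_\lambda/2\rceil}$, respectively.

Fix a place $w\mid D$ and a prime $\lambda$, and put $s=s_\lambda$. For $0\leq j\leq s$, let $v_j$ be the $\lambda$-length of $\Phi_w(A/Z[\lambda^j])$. By (\ref{E:length}), there is a $t$ such that $v_{j+1}-v_j$ equals $1$ for $j<t$ and equals $-1$ for $j\geq t$. Since $v_0$ and $v_s$ are non-negative, we have $v_j\geq\min\{j,s-j\}$. Consecutive terms are distinct, so $v_{\lfloor s/2\rfloor}+v_{\lceil s/2\rceil}\geq s$ for both parities of $s$.

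Taking the product over $\lambda$, we find that $c_w(A')c_w(A'')\geq\Nm\n$ for every $w\mid D$. Lemma~\ref{L:height}, applied to $A'$ and $A''$, now gives
\[
(\Nm\n)^{1/(2d)}\log D\leq C\big(h^+(A')+h^+(A'')\big)\leq C\big(h^+(A)+\log\Nm\n\big),
\]
which implies the lemma.
\end{proof}

The ideals $\n$ that arise in Lemma~\ref{L:cyclic} are closed under least common multiples. So one of them is a multiple of all the others; let $n(A)$ be its norm.

\begin{lemma}\label{L:class}
For $A,A'\in\calC_f$, the following hold:
\begin{enumerate}
\item $|h(A')-h(A)|\leq\frac12\log n(A)$, and $c_w(A')\leq n(A)c_w(A)$ for all $w\mid M_1$;
\item $n(A)$ belongs to the ideal $\Hom(A',A)\cdot\Hom(A,A')$ of $\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use an isogeny to regard $T_\lambda(A)$ and $T_\lambda(A')$ as Galois-stable lattices in the same two-dimensional $F_\lambda$-space. A suitable multiple of the second contains the first with cyclic quotient. So $A'\cong\mathfrak a\otimes_\OO(A/Z)$ for a fractional ideal $\mathfrak a$ and a $k$-rational submodule $Z\cong\OO/\n$.

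The ideal in (ii) is $\n$, and it contains $n(A)$. If $s$ is the class number of $F$, then $\mathfrak a^{\oplus s}\cong\OO^s$ and hence $(A')^s\cong(A/Z)^s$. So $A'$ and $A/Z$ have the same height and the same numbers $c_w$, which proves (i).
\end{proof}

\section{Lowering the discriminant}\label{S:lowering}

This section adapts the argument of Ribet and Takahashi \cite{RT} to the class $\calC_f$. For a Jacobian $J$, we have $X_w(J)=Y_w(J)$ and the pairing $u_J$ is positive definite. Denote the Gram determinant of a lattice $\Lambda\subseteq X_w(J)\otimes\QQ$ by $\det\Lambda$.

\begin{lemma}\label{L:gram}
Take $A\in\calC_f$ and $w\mid M_1$. Let $J/k$ be a Jacobian that is semistable at $w$, and let $\xi\colon J\to A$ be non-zero. Then $\det\xi^*X_w(A)=m(\xi)c_w(A)$.
\end{lemma}

\begin{proof}
We have $u_J(\xi^*x,\xi^*x')=u_A(x,\xi_*\xi^*x')$, so the determinant is $c_w(A)$ times the index of $\xi_*\xi^*X_w(A)$ in $Y_w(A)$. The polarization $\xi\xi^\vee$ is symmetric, so it induces this same map on the groups $X_w$ and on the groups $Y_w$. Its degree is therefore the square of the index.
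\end{proof}

Suppose that $D=D'pq$ with $p$ and $q$ prime, and set $J=J_0^D(N)$ and $J'=J_0^{D'}(pqN)$. There is an injective homomorphism
\begin{equation}\label{E:Ribet}
X_p(J)\hookrightarrow X_q(J')
\end{equation}
that preserves the monodromy pairings and commutes with $T_\ell$ for $\ell\nmid DN$. This is due to Ribet \cite{Rib3} for $D'=1$; for the general case see \cite{Buz} and \cite{RT}. The field $k$ is unramified at $p$ and $q$, so these groups and pairings do not change on extending scalars to $k$.

\begin{lemma}\label{L:step}
Suppose that $f$ occurs in $J$. Take $A\in\calC_f$, a non-zero $\xi\colon J_k\to A$, and places $w\mid p$ and $w'\mid q$ of $k$. There is an $A'\in\calC_f$ and a non-zero $\xi'\colon J'_k\to A'$ such that
\[
m(\xi')\leq c_w(A)\,c_{w'}(A')\,m(\xi).
\]
\end{lemma}

\begin{proof}
Using (\ref{E:Ribet}), view $\Lambda:=\xi^*X_w(A)$ as a subgroup of $X_q(J')$. By Hecke equivariance, it lies in $X_q(J'_f)\otimes\QQ$, it spans an $F$-line there, and it is stable under $\OO$. The variety $(J'_f)_k$ is isogenous to a power of $A$, and $X_{w'}(A)\otimes\QQ$ has dimension $1$ over $F$. So there is a homomorphism $\xi_0\colon J'_k\to A$ such that $\xi_0^*X_{w'}(A)$ spans the line $\Lambda\otimes\QQ$.

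The submodule $\OO\cdot\xi_0(T(J'))$ of $T(A)$ is open and Galois-stable. It is thus the Tate module of some $A'\in\calC_f$, and $\xi_0$ factors through a homomorphism $\xi'\colon J'_k\to A'$. The image of $T(J')$ generates $T(A')$ over $\OO$, so $\xi'_*Y_q(J')$ generates $Y_{w'}(A')$ over $\OO$.

Let $X^\#\subseteq X_{w'}(A')\otimes\QQ$ be the lattice dual to $Y_{w'}(A')$. It contains $X_{w'}(A')$ with index $c_{w'}(A')$. Take any $\phi\in\Lambda$ and write $\phi=\xi'^*x$ with $x\in X_{w'}(A')\otimes\QQ$. For $a\in\OO$ and $y\in Y_q(J')$, we have
\[
u_{A'}(x,a\xi'_*y)=u_{J'}(a\phi,y)\in\ZZ,
\]
since $a\phi\in\Lambda\subseteq X_q(J')$. Therefore $x\in X^\#$, and so $\Lambda\subseteq\xi'^*X^\#$. By Lemma~\ref{L:gram},
\[
m(\xi)c_w(A)=\det\Lambda\geq\det\xi'^*X^\#=m(\xi')/c_{w'}(A').\qedhere
\]
\end{proof}

\begin{prop}\label{P:transfer}
Keep the assumptions of Proposition~\ref{P:key} and set $H=h^+(A)+\log M$. There is an $A'\in\calC_f$ and a non-zero $\xi'\colon J_0(DN)_k\to A'$ such that
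\[
\log m(\xi')\leq\log m(\xi)+o(H)\quad\text{and}\quad h(A')=h(A)+o(H).
\]
\end{prop}

\begin{proof}
For each $p\mid D$, choose a place $w\mid p$ for which $c_w(A)$ is smallest, and call this value $c_p$. Apply Lemma~\ref{L:step} repeatedly at these places until the discriminant is $1$. By Lemma~\ref{L:class}(i), we obtain $A'$ and $\xi'$ with
\[
\log m(\xi')\leq\log m(\xi)+\sum_{p\mid D}\log c_p+\nu(D)\log n(A)
\]
and $|h(A')-h(A)|\leq\log n(A)$.

Lemma~\ref{L:height} gives $\sum_{p\mid D}c_p^{1/d}\log p\leq CH$, and in particular $\nu(D)=o(H)$. Take any $\varepsilon>0$. Since $\log c_p\leq\varepsilon c_p^{1/d}\log p+C_\varepsilon$, we have
\[
\sum_{p\mid D}\log c_p\leq C\varepsilon H+C_\varepsilon\nu(D).
\]
Lemma~\ref{L:cyclic} gives $\log n(A)\leq\varepsilon H/\log D+C_\varepsilon$. As $\nu(D)\leq2\log D$, we have
\[
\nu(D)\log n(A)\leq2\varepsilon H+C_\varepsilon\nu(D).
\]
Both quantities are therefore $o(H)$.
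\end{proof}

\section{Differentials at the cusp}\label{S:cusp}

Fix a multiple $N$ of $M$ and set $\mu=\mu(1,N)$. For holomorphic differentials on $X_0(N)(\CC)$, put $\langle\alpha,\beta\rangle=\frac i2\int\alpha\wedge\overline\beta$. Let $\omega_f=f\,dq/q$, and let $V_n$ denote the substitution $q\mapsto q^n$ on power series and on differentials. Define the polynomials
\[
\calE_p(z)=\begin{cases}1-a_pz/p+z^2/p&\text{if }p\nmid M,\\ 1-a_pz/p&\text{if }p\mid M.\end{cases}
\]
The Euler product of $f$ says that
\begin{equation}\label{E:euler}
{\prod}_p\calE_p(V_p)\ {\sum}_{n}\frac{a_n}{n}q^n=q.
\end{equation}

\subsection{Oldforms}

The next lemma is what makes our bounds independent of $N$.

\begin{lemma}\label{L:old}
Let $f_1,\dots,f_t$ be newforms of level $M$, not necessarily distinct. Let $\beta_{n,i}$, for $n\mid N/M$ and $1\leq i\leq t$, be complex numbers that are not all zero. Then
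\[
\sum_i\Big\|\sum_n\beta_{n,i}V_n\omega_{f_i}\Big\|^2\geq c_0\min_n\sum_i|\beta_{n,i}|^2\|\omega_{f_i}\|^2,
\]
where $c_0>0$ is absolute and the minimum is over those $n$ for which some $\beta_{n,i}$ is non-zero.
\end{lemma}

\begin{proof}
By the Rankin--Selberg method, the inner product of $\sum b_jq^j\,dq/q$ and $\sum b'_jq^j\,dq/q$ is a fixed multiple of the residue of $\sum b_j\overline{b'_j}j^{-s}$ at $s=2$. Comparing Euler factors, we find that the Gram matrix of the $V_n\omega_f$ is $\|\omega_f\|^2\bigotimes_{p\mid N/M}G_p$, where
\[
(G_p)_{a,b}=\int_{|z|=1}z^{a-b}|\calE_p(z)|^{-2}\,|dz|\ \Big/\int_{|z|=1}|\calE_p(z)|^{-2}\,|dz|.
\]
The matrix $G_p$ has diagonal entries $1$. The reciprocal roots of $\calE_p$ have absolute value at most $p^{-1/2}$, so the eigenvalues of $G_p$ are at least
\[
\theta_p:=(1-p^{-1/2})^4/(1+p^{-1/2})^4.
\]

We prove the inequality with constant $\prod_p\min\{1,2\theta_p\}$, by induction on the number of tensor factors. Choose a factor $p$ and split the array $(\beta_{n,i})$ into pieces according to the value of $\ord_p(n)$. If exactly one piece is non-zero, then $G_p$ can be removed without changing the left side. Otherwise, the left side is at least $\theta_p$ times a sum of at least two terms, and the inductive hypothesis applies to each of them. Since $2\theta_p\geq1$ for all large $p$, the lemma follows.
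\end{proof}

\subsection{Integrality}

Take $A\in\calC_f$ and a non-zero $\xi\colon J_0(N)_k\to A$. Put $B=\Res_{k/\QQ}A$ and let $\xi_B\colon J_0(N)\to B$ be the corresponding homomorphism over $\QQ$. It is surjective, since $B$ is isogenous to $A_f$, and we identify $\End^0(B)$ with $E$.

Let $L$ be a number field that contains $k(A[15])$ and all the conjugates of $E$. The variety $B$ is semistable over $k(A[15])$, since $B_k$ is isogenous to a power of $A$. The ramification indices of $k(A[15])/\QQ$ are at most
\[
e:=4\,|\GL_{2d}(\ZZ/15\ZZ)|.
\]
We say that an invariant differential on $A_L$ or $B_L$ is \emph{integral} if it extends to the N\'eron model over $\OO_L$.

Fix an embedding $\sigma\colon E\to L$, and let $\eta$ be a non-zero integral differential on $B_L$ on which $E$ acts through $\sigma$. By the theory of newforms, there are $\beta_n\in L$ such that
\[
\xi_B^*\eta=\sum_{n\mid N/M}\beta_nV_n\omega_{\sigma f}.
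\]
The proof of the following lemma combines the integrality argument of Edixhoven \cite{Edi} with congruences that go back to Honda \cite{Hon}.

\begin{lemma}\label{L:integral}
Let $v$ be a valuation of $L$ above $p$ with $v(p)=1$. For all $n$, we have:
\begin{enumerate}
\item $v(\beta_n)\geq0$ if $p\nmid M_2$;
\item $v(\beta_n)\geq1/e$ if $p\mid M_2$ and $p>e$;
\item $v(\beta_n)\geq-C$ if $p\mid M_2$ and $p\leq e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calB$ be the N\'eron model of $B$ over $\ZZ_p$, and choose coordinates on its formal group. The standard model of $X_0(N)$ over $\ZZ$ is smooth along the cusp $\infty$, with completion $\ZZ[[q]]$, cf.~\cite{KM}. By the N\'eron mapping property, $\xi_B$ defines a point $P(q)$ of the formal group with coordinates in $q\ZZ_p[[q]]$. The series $\eta(\log P)$ is the formal integral of $\xi_B^*\eta$. So by (\ref{E:euler}) for $\sigma f$,
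\[
{\sum}_n\beta_nq^n={\prod}_\ell\calE_\ell(V_\ell)\,\eta(\log P).
\]
The operators with $\ell\neq p$ are $v$-integral. It thus suffices to prove the stated bounds for the coefficients of $\calE_p(V_p)\eta(\log P)$.

The formal logarithm has integral partial derivatives, so its terms of degree $j$ have coefficients of valuation at least $-v(j)$. In particular, points that are congruent modulo $p$ have logarithms that are congruent modulo $p$.

\smallskip
\noindent$\bullet$ Suppose that $p\nmid M$. By the Eichler--Shimura relation, $a_p\in\End^0(B)$ reduces to the sum of Frobenius and Verschiebung. Let $U$ be a tuple of power series over $\ZZ_p$, without constant terms, that lifts this endomorphism of the formal group modulo $p$. We claim that $\Theta:=\log\circ\,U-a_p\log$ is divisible by $p$.

A non-zero multiple of $a_p$ is an endomorphism of $\calB$, so $\Theta$ has bounded denominators. Moreover, $\Theta$ is additive modulo $p$ for the formal group law. If the claim fails, then for some $j\geq0$ the series $p^j\Theta$ reduces to a non-zero homomorphism from the formal group of $\calB_{\FF_p}$ to a power of $\widehat{\mathbb G}_a$. This is impossible, since multiplication by $p$ is an isogeny on the source and is zero on the target.

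Frobenius sends $P(q)$ to $P(q^p)$. The characteristic equation of Frobenius and the claim now give
\[
(V_p^2-a_pV_p+p)\log P\equiv0\pmod p.
\]
Since $\calB$ is an abelian scheme, $\eta$ is integral on its Lie algebra. Applying $\eta$ and dividing by $p$ gives (i).

\smallskip
\noindent$\bullet$ Suppose that $p\mid M_1$. The identity component of $\calB_{\FF_p}$ is a torus whose Frobenius endomorphism is multiplication by $a_pp$. Hence $(p-a_pV_p)\log P\equiv0\pmod p$. The identity component of $\calB$ commutes with base change, so (i) follows as before.

\smallskip
\noindent$\bullet$ Suppose that $p\mid M_2$; we then have $\calE_p=1$. Let $R$ be the valuation ring of the completion of $k(A[15])$ at $v$. Consider the natural map from $\calB_R$ to the N\'eron model of $B$ over $R$. On the identity components of the special fibers, it goes from a unipotent group to a semiabelian variety and is thus trivial. So all the coefficients of the image of $P$ have valuation at least $1/e$. The coefficients of $\eta(\log P)$ therefore have valuation at least $\min_{j\geq1}(j/e-v(j))$. This minimum equals $1/e$ when $p>e$, and it is always at least $-C$.
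\end{proof}

\begin{lemma}\label{L:eigen}
We have
\[
\frac1{[L:\QQ]}\sum_{\iota\colon L\to\CC}\log\|\iota(\xi_B^*\eta)\|^2\geq\log\mu+\frac2e\log M_2-o(\log M).
\]
\end{lemma}

\begin{proof}
Put $Q_\iota=\|\iota(\xi_B^*\eta)\|^2>0$. Apply Lemma~\ref{L:old} to the newforms $\iota\sigma f$ and the numbers $\iota(\beta_n)Q_\iota^{-1/2}$. We obtain an $n$ such that $\beta_n\neq0$ and
\[
1\geq\frac{c_0}{[L:\QQ]}\sum_\iota Q_\iota^{-1}|\iota(\beta_n)|^2\|\omega_{\iota\sigma f}\|^2.
\]
Now replace the arithmetic mean by the geometric mean. By Lemma~\ref{L:integral} and the product formula, the geometric mean of the $|\iota(\beta_n)|$ is at least $cM_2^{1/e}$.

By Hoffstein and Lockhart \cite{HL}, a newform of level $M$ has squared norm $\gg_\varepsilon M^{1-\varepsilon}$ on $X_0(M)$. Pulling back to $X_0(N)$, we have $\|\omega_{\iota\sigma f}\|^2\gg_\varepsilon\mu M^{-\varepsilon}$.
\end{proof}

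\subsection{The degree on $X_0(N)$}

\begin{prop}\label{P:cusp}
For $A\in\calC_f$ and a non-zero $\xi\colon J_0(N)_k\to A$, we have
\[
\log m(\xi)\geq d\log\mu+2h(A)+\frac{2d}e\log M_2-o(H),
\]
where $H=h^+(A)+\log M$.
\end{prop}

\begin{proof}
Let $\Omega$ be the module of integral differentials on $A_L$. For each embedding $\tau\colon F\to L$, the submodule on which $F$ acts through $\tau$ has rank $1$. After enlarging $L$, we may assume that it has a generator $\omega_\tau$. The idempotents of $F\otimes L$ lie in $d_F^{-1}(\OO\otimes\OO_L)$, so the span of the $\omega_\tau$ contains $d_F\Omega$.

Set $s=\bigwedge_\tau\omega_\tau$ and $\|s\|_\iota^2=2^{-d}|\int_{\iota A(\CC)}\iota s\wedge\overline{\iota s}|$. The definition of the Faltings height and (\ref{E:disc}) give
\[
\frac1{[L:\QQ]}\sum_\iota\log\|s\|_\iota^2\leq-2h(A)+o(H).
\]
The Gram determinant of the differentials $\iota(\xi^*\omega_\tau)$ equals $m(\xi)\|s\|_\iota^2$; this says that $m(\xi)$ is the volume of $\iota A^\vee(\CC)$ for the Riemann form of $\xi\xi^\vee$. These differentials are orthogonal, since they have different systems of eigenvalues for the self-adjoint operators $T_\ell^2$. Therefore,
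\begin{equation}\label{E:sum tau}
\log m(\xi)\geq2h(A)+\sum_\tau\frac1{[L:\QQ]}\sum_\iota\log\|\iota(\xi^*\omega_\tau)\|^2-o(H).
\end{equation}

Fix $\tau$, and extend it to an embedding $\sigma\colon E\to L$. Using the projection $B_k\to A$, view $\omega_\tau$ as an integral differential on $B_L$. We now bound the denominator of its component $\omega_\sigma$ in the $\sigma$-eigenspace; we may choose $\sigma$ so that $\omega_\sigma\neq0$.

Let $G=\Gal(k/\QQ)$. The ring $\End(B)\subseteq E$ is graded by $G$, and its graded pieces $R_\gamma=\Hom({}^\gamma\!A,A)$ are invertible $\OO$-modules. So on the $\tau$-eigenspace, the operator $\epsilon_\gamma=r^*/\sigma(r)$ does not depend on the choice of a non-zero $r\in R_\gamma$. The $\epsilon_\gamma$ define an action of $G$ whose invariants form the $\sigma$-eigenspace. Hence
\[
\omega_\sigma=|G|^{-1}{\sum}_\gamma\epsilon_\gamma\omega_\tau.
\]
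Since $\gamma^2=1$, Lemma~\ref{L:class}(ii) lets us write $n(A)=\sum_ir_ir_i'$ with $r_i,r_i'\in R_\gamma$. Then $n(A)\epsilon_\gamma=\sum_i\sigma(r_i')r_i^*$ preserves integrality. It follows that $\eta:=|G|\,n(A)\,\omega_\sigma$ is integral.

Distinct eigenspaces of $E$ pull back to orthogonal spaces, so
\[
\|\iota(\xi^*\omega_\tau)\|\geq\frac{\|\iota(\xi_B^*\eta)\|}{|G|\,n(A)}
\]
for every $\iota$. We have $\log(|G|\,n(A))=o(H)$ by (\ref{E:disc}) and Lemma~\ref{L:cyclic}. The proposition now follows from (\ref{E:sum tau}) and Lemma~\ref{L:eigen}.
\end{proof}

\subsection{Proof of Proposition~\ref{P:key}}

Take $A'$ and $\xi'$ as in Proposition~\ref{P:transfer} and apply Proposition~\ref{P:cusp} to them. Since $\mu(1,DN)\geq\mu(D,N)$, we obtain
\begin{equation}\label{E:almost}
\log m(\xi)\geq d\log\mu(D,N)+2h^+(A)+\frac{2d}e\log M_2-o(H).
\end{equation}

At each prime $p$, a subgroup of index at most $e$ in the inertia group acts unipotently in the two-dimensional $\lambda$-adic representations attached to $f$, for $\lambda\nmid p$. When $p>e$, these representations are thus tame and $\ord_p(M)\leq2$. When $p\leq e$, the standard bound for the different of a local extension of bounded degree gives $\ord_p(M)\leq C$. By Lemma~\ref{L:height}, we deduce that
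\[
H\leq h^+(A)+C(\log M_1+\log M_2)\leq C\big(h^+(A)+\log M_2\big).
\]
So the right side of (\ref{E:almost}) is at least $d\log\mu(D,N)+\kappa H-C$.\qed

\section{Quadratic twists}\label{S:twists}

Let $K$ be the compositum of all quadratic fields, and set $J=J_0^D(N)$ with $D>1$. By \S\ref{SS:newforms}, every geometric homomorphism between the varieties $A_f$, for $f$ occurring in $J$, is defined over $K$. So the same is true of every endomorphism, and hence of every abelian subvariety, of $J_\CC$.

We need an isogeny estimate over the infinite extension $K$. The device of enlarging the field one prime at a time is borrowed from Masser \cite{Mas}.

\begin{lemma}\label{L:isogeny K}
Let $\Pi$ be an abelian variety of dimension $g$ over a number field $L\subseteq K$, all of whose geometric endomorphisms are defined over $K$. If $B/K$ is isogenous to $\Pi_K$, then there are isogenies between them, in both directions, of degree at most $C([L:\QQ]h^+(\Pi))^C$.
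\end{lemma}

\begin{proof}
Every geometric isogeny $\Pi\to B$ is defined over $K$. Choose one of least degree $n$. For each prime $\ell\mid n$, the $\ell$-primary part of its kernel is defined over $K\cap L(\Pi[\ell^\infty])$. The Galois group of this field over $L$ is an elementary abelian $2$-group and is a subquotient of $\GL_{2g}(\ZZ_\ell)$.

Such a group has order at most $C$. For $\ell=2$, this holds because $\GL_{2g}(\ZZ_2)$ has finite rank. For odd $\ell$, a Sylow $2$-subgroup of $\GL_{2g}(\ZZ_\ell)$ is a finite linear group in characteristic $0$, and we can use Jordan's theorem.

Therefore $B$ has a model that is isogenous to $\Pi$ over a field of degree at most $C^{\nu(n)}[L:\QQ]$. By Theorem~\ref{T:MW} and the minimality of $n$,
\[
n\leq C\big(C^{\nu(n)}[L:\QQ]h^+(\Pi)\big)^C.
\]
Since $\nu(n)=o(\log n)$, this bounds $n$ as required. There is an isogeny in the other direction of degree at most $n^{2g}$.
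\end{proof}

We now extend Proposition~\ref{P:key} to maps that are not defined over $k_f$. Call a newform $f$ \emph{minimal} if it occurs in $J$ and none of its twists that occur in $J$ has smaller level.

\begin{lemma}\label{L:twist}
Let $f_0$ be a minimal newform of level $M_0$. Take $A\in\calC_{f_0}$ of dimension $d$ and a non-zero $\xi\colon J_K\to A_K$. Then
\[
\log m(\xi)\geq d\log\mu(D,N)+\kappa\,(h^+(A)+\log M_0)-C.
\]
\end{lemma}

\begin{proof}
Put $k=k_{f_0}$. In $\Hom^0(J_K,A_K)$, write $\xi=\sum_\chi\xi_\chi$, where $\Gal(K/k)$ acts on $\xi_\chi$ by the character $\chi$. This group acts trivially on $\Hom^0(A_K^\vee,A_K)$, so $\xi_\chi\xi_{\chi'}^\vee=0$ for $\chi\neq\chi'$. Hence $\xi\xi^\vee=\sum_\chi\xi_\chi\xi_\chi^\vee$, and each non-zero term is a positive rational multiple of a polarization. So if $2^r\xi_\chi$ is a non-zero homomorphism, then
\begin{equation}\label{E:component}
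m(2^r\xi_\chi)\leq4^{rd}\,m(\xi).
\end{equation}

For a prime $p\nmid2M_0$, the inertia group at $p$ in $\Gal(K/\QQ)$ is generated by an involution $\gamma_p\in\Gal(K/k)$. Let $S(\chi)$ be the finite set of such $p$ with $\chi(\gamma_p)=-1$. Among the $\chi$ with $\xi_\chi\neq0$, choose one for which $S=S(\chi)$ is maximal under inclusion. Then
\[
\prod_{p\in S}(1-\gamma_p)\,\xi=2^{|S|}\sum_{S(\chi')=S}\xi_{\chi'}.
\]
The characters in this sum differ from $\chi$ by restrictions of quadratic Dirichlet characters that are unramified outside $2M_0$. These form a group of rank at most $\nu(M_0)+2$. So applying that many further operators $1+\chi(\gamma)\gamma$, with suitable $\gamma\in\Gal(K/k)$, removes all the terms with $\chi'\neq\chi$. Thus $2^r\xi_\chi$ is a homomorphism for $r=|S|+\nu(M_0)+2$.

Extend $\chi$ to a quadratic Dirichlet character, and let $f$ be the newform attached to $f_0\otimes\chi$. We may regard $2^r\xi_\chi$ as a $k$-homomorphism from $J_k$ to the twist of $A$ by $\chi$. Therefore $f$ occurs in $J$. We have $k_f=k$, and the twist of $A$ lies in $\calC_f$ and has height $h(A)$.

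The level $M$ of $f$ is divisible by each prime of $S$, and $M\geq M_0$ by minimality. Hence $r=o(\log M)$. By Proposition~\ref{P:key} and (\ref{E:component}),
\[
\log m(\xi)\geq d\log\mu(D,N)+\kappa\,(h^+(A)+\log M)-o(\log M).
\]
The lemma follows after halving $\kappa$.
\end{proof}

\section{Proof of Theorem~\ref{T:abelian}}\label{S:proof}

For each newform $f$ with $M_1>1$, fix a variety $A(f)\in\calC_f$. These choices do not depend on $D$ or $N$.

Set $J=J_0^D(N)$ and $\mu=\mu(D,N)$, and let $\xi\colon J_\CC\to B$ be surjective with $\dim B=g$. Let $\xi_0\colon J_K\to B_0$ be the quotient by the identity component of $\ker\xi$. If $n_0$ is the degree of the induced isogeny $B_0\to B$, then
\[
m(\xi)=n_0\,m(\xi_0).
\]
There are minimal newforms $f_i$, with levels $N_i$, such that $B_0$ is isogenous over $K$ to
\[
\Pi={\prod}_iA_i^{s_i},
\]
where the varieties $A_i=A(f_i)$ are pairwise non-isogenous over $\Qbar$. Define
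\[
H={\sum}_i\big(h^+(A_i)+\log N_i\big).
\]
The variety $\Pi$ is defined over the compositum of the fields $k_{f_i}$. So by (\ref{E:degree k}) and Lemma~\ref{L:isogeny K}, there are isogenies between $B_0$ and $\Pi$, in both directions, of degree $\exp(o(H))$.

Compose $\xi_0$ with such an isogeny $B_0\to\Pi$, and let $\xi_i\colon J_K\to A_i^{s_i}$ be the components of the result. Since $\xi_i\xi_j^\vee=0$ for $i\neq j$, we have
\begin{equation}\label{E:split}
\log m(\xi_0)\geq{\sum}_i\log m(\xi_i)-o(H).
\end{equation}

\begin{lemma}\label{L:minkowski}
For each $i$, there is a non-zero $\xi_i'\colon J_K\to A_i$ with $s_i\log m(\xi_i')\leq\log m(\xi_i)+o(H)$.
\end{lemma}

\begin{proof}
Write $A=A_i$, $s=s_i$ and $\OO=\End(A)$, and let $F$ be the fraction field of $\OO$. Fix a polarization $\psi\colon A^\vee\to A$ of degree $b^2$. We have $\xi_i\xi_i^\vee=Q\psi$ for a totally positive symmetric $s\times s$ matrix $Q$ over $F$. Then
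\[
m(\xi_i)=b^s\Nm_{F/\QQ}(\det Q)\quad\text{and}\quad m(x\xi_i)=b\Nm_{F/\QQ}(xQx^t)
\]
for every non-zero $x\in\OO^s=\Hom(A^s,A)$.

Give $\OO^s$ the quadratic form $\sum_\tau\tau(xQx^t)/\tau(\det Q)^{1/s}$, where $\tau$ runs over the real embeddings of $F$. Its covolume is $d_F^{s/2}$. By Minkowski's theorem and the inequality of arithmetic and geometric means, some non-zero $x$ satisfies
\[
\Nm_{F/\QQ}(xQx^t)\leq Cd_F\Nm_{F/\QQ}(\det Q)^{1/s}.
\]
Take $\xi_i'=x\xi_i$ and use (\ref{E:disc}).
\end{proof}

Apply Lemma~\ref{L:twist} to each $\xi_i'$. Since $\sum_is_i\dim A_i=g$, the inequality (\ref{E:split}) gives
\begin{equation}\label{E:final}
\log m(\xi)\geq g\log\mu+\log n_0+\kappa H-C.
\end{equation}
We have $\log D\leq H$, because $D$ divides each $N_i$. There is an isogeny $\Pi\to B$ of degree $n_0\exp(o(H))$, so $h(B)\leq CH+\frac12\log n_0$. Part (i) of Theorem~\ref{T:abelian} is thus a consequence of (\ref{E:final}).

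Finally, suppose that $m(\xi)^{1/g}\leq T\mu$. By (\ref{E:final}), the numbers $H$ and $n_0$ are bounded in terms of $g$ and $T$. The levels $N_i$ are then bounded, so there are only finitely many possibilities for the newforms $f_i$ and hence for $\Pi$. The variety $B$ is the quotient of $\Pi_\CC$ by a subgroup of bounded order. This proves part (ii).\qed

\end{document}
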